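\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\Err}{\mathcal E}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\title{The sharp mesoscopic central limit theorem for $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the Sobolev regularity under which the mesoscopic linear statistics of a $\beta$-ensemble satisfy the central limit theorem in the bulk. For compactly supported test functions it is $H^{1/2}$ when $\beta<4$, $H^{1/2}$ with a logarithmic correction when $\beta=4$, and $H^{1-2/\beta}$ when $\beta>4$. The potential may be multi-cut or critical, and the scale may be any $1/N\ll\ell\ll1/\log N$. Counterexamples show that neither the exponents nor the range of scales can be improved. The proof uses a rigidity estimate valid for arbitrary potentials, loop equations for ratios of characteristic polynomials, and a complex transport.
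\end{abstract}

\section{Introduction}

The $\beta$-ensemble with potential $V$ is the system of $N$ real particles whose law has density proportional to
\begin{equation}\label{law}
\prod_{i<j}|\lambda_i-\lambda_j|^\beta\, e^{-N\sum_iV(\lambda_i)} .
\end{equation}
For $\beta=1,2,4$ the particles are the eigenvalues of an invariant random matrix. We study the linear statistics
\[
X_N(f)=\sum_{i=1}^Nf\Big(\frac{\lambda_i-E}{\ell}\Big)-N\int f\Big(\frac{t-E}{\ell}\Big)\,d\mu_V(t),
\]
where $\mu_V$ is the equilibrium measure, $E$ is in the bulk, and $1/N\ll\ell=\ell_N\ll1$.

At the microscopic scale the particles are described by the $\mathrm{Sine}_\beta$ process \cite{VV}. At the macroscopic scale Johansson \cite{J} proved a central limit theorem for smooth $f$, later extended in \cite{BG,Sh,BLS,LLW}. He conjectured that it holds as soon as the limiting variance is finite, which in the bulk means $f\in H^{1/2}$. In between, Bekerman and Lodhia \cite{BL} proved that $X_N(f)$ is asymptotically Gaussian for $\ell=N^{-\alpha}$, $f\in C^5$ and one-cut, off-critical $V\in C^6$. Peilen \cite{P} reached all mesoscopic scales and non-critical multi-cut potentials, for $f\in C^{13}$. The circular ensemble is treated in \cite{L}, and logarithmic singularities in \cite{BMP}.

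Results close to $H^{1/2}$ have concerned special models: Wigner matrices \cite{SW,LS}, the circular ensemble and $\mathrm{Sine}_\beta$ for $\beta\le2$ \cite{G}, and $H^{1/2+\varepsilon}$ functions for the Gaussian $\beta$-ensemble at the macroscopic scale \cite{Z} (see Remark \ref{macro} on the range of $\beta$). There are also signs of an obstruction at large $\beta$. On the circle, the variance can diverge for $f\in H^{1/2}$ when $\beta=4$ \cite{JM,L}. The pair correlation of $\mathrm{Sine}_\beta$ has an oscillating term of size $r^{-4/\beta}$ \cite{QV,A}, which is not integrable when $\beta\ge4$.

We find the optimal regularity for every $\beta>0$, with no global assumption on $\mu_V$. The results are stated below. Section 2 proves the central limit theorem and Section 3 contains the counterexamples.

\subsection{Definitions and Background}

Let $\PP$ and $\E$ refer to the law \eqref{law}. If $V$ is continuous and $\liminf_{|t|\to\infty}V(t)/(\beta\log|t|)>1$, the energy
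\[
\int V\,d\nu-\frac\beta2\iint\log|s-t|\,d\nu(s)\,d\nu(t)
\]
has a unique minimiser $\mu_V$ among probability measures, and $\mu_V$ has compact support. Put $H(z)=\int\log|z-t|\,d\mu_V(t)$. By \cite[Theorem I.1.3]{ST} there is a constant $c_V$ such that $\mathcal V=V/\beta-c_V$ satisfies
\begin{equation}\label{EL}
H\le\mathcal V\ \text{ a.e. on }\R,\qquad H\ge\mathcal V\ \text{ on }\supp\mu_V .
\end{equation}
With $\hat f(\xi)=\int f(x)e^{-i\xi x}dx$, we set
\[
\sigma_f^2=\frac1{2\beta\pi^2}\iint\Big(\frac{f(x)-f(y)}{x-y}\Big)^2dx\,dy=\frac1{2\beta\pi^2}\int|\xi||\hat f(\xi)|^2d\xi,
\]
\[
\Omega_\beta(\xi)=\begin{cases}|\xi|&\text{if }\beta<4,\\ |\xi|\log(2+|\xi|)&\text{if }\beta=4,\\ |\xi|^{2-4/\beta}&\text{if }\beta>4.\end{cases}
\]

\subsection{Results}

\begin{hyp}\label{hyp}
\leavevmode
\begin{itemize}
\item $V$ is locally Lipschitz and $\liminf_{|t|\to\infty}V(t)/(\beta\log|t|)>1$.
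\item In a neighbourhood of $E$, $V$ is $C^4$ and $\mu_V$ has a continuous positive density $\rho_V$.
\end{itemize}
\end{hyp}

\begin{thm}\label{main}
Let $\beta>0$, assume Hypothesis \ref{hyp}, and let $N\ell\to\infty$ and $\ell\log N\to0$. Let $f\in L^2(\R)$ be real and compactly supported, with $\int\Omega_\beta|\hat f|^2<\infty$. Then
\[
X_N(f)\longrightarrow\mathcal N(0,\sigma_f^2)
\]
in law and with its first two moments. If $f\in C^2$, all moments converge.
\end{thm}

For $\beta<4$ the only condition on $f$ is thus $\sigma_f<\infty$, and $f$ may be unbounded. The next theorem shows that the other restrictions are needed.

\begin{thm}\label{sharp}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\beta>4$, assume Hypothesis \ref{hyp}, and let $\ell=N^{-\alpha}$ with $3/4\le\alpha<1$. For every $s<1-2/\beta$ there is a compactly supported $f\in H^s$ such that $X_N(f)$ is not tight.
\item[(b)] Let $\beta=4$, $V(t)=t^2$ and $E=0$. There are scales as in Theorem \ref{main} and a compactly supported $f\in H^{1/2}$ such that $X_N(f)$ is not tight.
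\item[(c)] Let $\beta<2$ and $\ell=1/\log N$. There is a potential satisfying Hypothesis \ref{hyp} at $E=0$ such that, for every $f\in H^{1/2}$ supported in $[-1,1]$ with $\int f\ne0$, $X_N(f)$ does not converge in law to $\mathcal N(0,\sigma_f^2)$.
\end{enumerate}
\end{thm}

For regular potentials the larger scales can be reached as well. In particular, Johansson's conjecture holds in the bulk when $\beta<4$.

\begin{cor}\label{cor}
Suppose in addition that $V\in C^8(\R)$ is one-cut and off-critical. That is, $\rho_V(t)=S_V(t)\sqrt{(t-a_-)(a_+-t)}$ on $\supp\mu_V=[a_-,a_+]$ with $S_V>0$, and $H<\mathcal V$ off the support. Let $f\in H^s$ be real and compactly supported, with $s=1/2$ if $\beta<4$ and $s>1-2/\beta$ if $\beta\ge4$. Then $X_N(f)\to\mathcal N(0,\sigma_f^2)$ in law whenever $1/N\ll\ell\ll1$. If $\supp f\subset(a_-,a_+)$, then $\sum f(\lambda_i)-N\int f\,d\mu_V$ converges in law to the Gaussian variable of Johansson's theorem.
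\end{cor}

We do not treat the edge, nor the endpoint regularity in Corollary \ref{cor} when $\beta\ge4$.

The proof starts from a rigidity estimate with error $\log N$ for arbitrary potentials, which replaces that of \cite{BEY}. It adapts the classical maximum principle argument for Fekete points; related one-particle arguments for Coulomb gases are in \cite{T,CH}. We then decompose $f$ in frequency, as in \cite{SW,LS}. The critical frequency is that of a lattice with the local density of the particles. Below it we use the loop equation for a ratio of characteristic polynomials, an equation of the type studied in \cite{DL,BH}, and turn it into a two-term recursion. Above it we continue a transport of the particles to imaginary times, in the spirit of McBryan and Spencer \cite{MS}. This produces the exponent $4/\beta$.

\section{Proof of Theorem \ref{main}}

Set $b=\beta/2$. Constants, including those in $\lesssim$, depend on $\beta,V,E$ and on the order of any fixed moment. We write $\|\cdot\|_q$ for the norm of $L^q(\PP)$, and $\|\cdot\|_{L^p}$ for Lebesgue norms. The letter $Z$ denotes a nonnegative \emph{sub-Gaussian} variable, meaning that $\|Z\|_q\le C\sqrt q$ for all $q\ge1$ with one constant $C$. Averages of such variables are sub-Gaussian. We write $\varphi[s,t]=(\varphi(s)-\varphi(t))/(s-t)$, and fix a smooth even function $\omega$ with $\mathbf 1_{[-1,1]}\le\omega\le\mathbf 1_{[-2,2]}$.

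We use the microscopic variable $x=2\pi\rho_V(E)N(\lambda-E)$ and put $L=2\pi\rho_V(E)N\ell$, which is assumed large. Let $x_j$ be the rescaled particles, $W(x)=NV(\lambda)$, and $\mu$ the image of $N\mu_V$. Near $0$ the density of $\mu$ is $k(x)/2\pi$ with $k(0)=1$, so the critical frequency is $1$. Let $\I=[-c_0N,c_0N]$, with $c_0$ so small that $1/2\le k\le2$ and $W^{(p)}=O(N^{1-p})$, $p\le4$, on $10\I$. Define
\[
M=\sum_j\delta_{x_j}-\mu,\quad P(z)=\prod_j(z-x_j),\quad S=\frac{P'}P,\quad m(z)=\int\frac{d\mu(t)}{z-t},\quad U=S-m .
\]
Then $X_N(f)=M(f(\cdot/L))$. After changing $\ell$ by a constant factor, we may assume $\supp f\subset[-1,1]$.

\subsection{Rigidity}

\begin{prop}\label{rigid}
There is a random variable $\Lambda\in[\log N,N]$ with $\E e^{c\Lambda}\le N^C$ such that
\[
|M(\varphi)|\lesssim\Lambda\big(\|\varphi\|_{L^\infty}+d^2\|\varphi''\|_{L^\infty}\big)
\]
for all $d\ge1$ and all $\varphi\in C^2$ supported in an interval of length $d$. For $d\ge N$ no condition on the support is needed.
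\end{prop}

\begin{proof}
We work with the original variables. Given the other particles, $\lambda_j$ has density proportional to $q_j^\beta$, where $q_j(t)=e^{-N\mathcal V(t)}\prod_{i\ne j}|t-\lambda_i|$. Let $J$ be a compact interval. On subintervals of length $1/N$ the weight varies by a bounded factor. Markov's inequality for polynomials therefore shows that $q_j$ is Lipschitz on $J$ with constant $C_JN^3\max_Jq_j$, and so
\begin{equation}\label{BM}
\int_Jq_j^\beta\ge c_JN^{-3}\max_Jq_j^\beta .
\end{equation}
Take first $J=[-1,1]$. A polynomial $p$ of degree at most $N$ satisfies $|p(t)|\le(2|t|)^N\max_J|p|$ off $J$. By the growth of $V$, the conditional density is thus at most $C^N|t|^{-cN}$ for large $|t|$. Hence we can fix $J\supset\supp\mu_V$ such that the event $\mathcal A=\{\forall j,\ \lambda_j\in J\}$ has probability at least $1-e^{-N}$.

Let $Y=\max_j\,(\max_Jq_j/q_j(\lambda_j))$. By \eqref{BM}, $\PP(\mathcal A,\,Y>t)\lesssim N^4t^{-\beta}$. Put $\Lambda=N\wedge\log(NY)$ on $\mathcal A$ and $\Lambda=N$ elsewhere. Then $\E e^{c\Lambda}\le N^C$. The claim is trivial when $\Lambda=N$, so assume $\Lambda<N$.

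Set
\[
u(z)=\sum_j\log|z-\lambda_j|-NH(z),\qquad \mathfrak m=\max_{t\in J}\Big(\sum_j\log|t-\lambda_j|-N\mathcal V(t)\Big).
\]
By \eqref{EL}, $u\le\mathfrak m$ on $\supp\mu_V$. The principle of domination \cite[Theorem II.3.2]{ST} extends this inequality to $\mathbb C$. Since $u(\infty)=0$, we get $\mathfrak m\ge0$.

For a lower bound, note that $\log q_j(\lambda_j)\ge\mathfrak m-C\Lambda$. Also $|\lambda_i-\lambda_j|\gtrsim(N^3Y)^{-1}$, because $q_j$ is Lipschitz and vanishes at $\lambda_i$. Let $\varepsilon=(NY)^{-5}$ and $|z-\lambda_j|=\varepsilon$. Then
\[
\prod_{i\ne j}|z-\lambda_i|\ge\frac12\prod_{i\ne j}|\lambda_j-\lambda_i|,\qquad H(z)\le\mathcal V(\lambda_j)+C\varepsilon\log(1/\varepsilon).
\]
The second bound holds because $H$ is the Poisson integral of its values on $\R$, which are at most $\mathcal V$ and grow logarithmically. Hence $u\ge\mathfrak m-C\Lambda$ on these $N$ disjoint circles.

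The function $\tilde u=u-\sum_j\log(1\wedge|z-\lambda_j|/\varepsilon)$ is superharmonic on the Riemann sphere minus the circles, and equals $u$ on them. So $\tilde u\ge\mathfrak m-C\Lambda$ everywhere. Evaluating at $\infty$ gives $\mathfrak m\lesssim\Lambda$. Thus $|u|\lesssim\Lambda+|u-\tilde u|$, and $\int_{\mathbb C}|u-\tilde u|\lesssim N\varepsilon^2$.

If $\varphi(\lambda)$ is supported in an interval of length $d'\gtrsim1/N$, put $\tilde\varphi(t+is)=\varphi(t)\omega(s/d')$. The bound follows from $M(\varphi)=\frac1{2\pi}\int_{\mathbb C}u\,\Delta\tilde\varphi$. When $d\ge N$, first cut $\varphi$ off outside a neighbourhood of $J$.
\end{proof}

In particular $\|\Lambda\|_q\lesssim\log N$, and $\E e^{t\Lambda}\le N^{Ct}$ for $0\le t\le c$. A dyadic partition of unity around $x$ gives
\begin{equation}\label{crude}
|U(x+i\eta)|\lesssim\Lambda/\eta\qquad(x\in\R,\ \eta\ge1).
\end{equation}

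\subsection{Loop Equations}

For a vector field $v=(v_j)$ depending on the configuration, let
\[
\D v=\sum_j\Big(\partial_jv_j+\beta\sum_{i\ne j}\frac{v_j}{x_j-x_i}-W'(x_j)v_j\Big).
\]
Integration by parts gives $\E[F\,\D v]=-\E[v\cdot\nabla F]$. To localise, let $\tau(t)=\omega(t/2c_0N)$. For $x\in\I$ and $|z-x|\le c_0N/2$, the function $\theta_z(t)=(\tau(t)-1)/(z-t)$ satisfies $\theta_z^{(p)}=O(N^{-1-p})$. Define
\[
h(x,z)=\sum_j\frac{W'(x)-(\tau W')(x_j)}{z-x_j}+b\sum_{i,j}\theta_z[x_i,x_j],
\]
and let $\bar h(x,z)$ be the same expression with sums replaced by integrals against $\mu$.

\begin{prop}\label{loop}
Let $x\in\I$, and let $z$ and $w\notin\R$ be within $c_0N/2$ of $x$. Put $R=P(z)/P(w)$ and $v_j=\tau(x_j)R/(z-x_j)$. Then
\[
\D v=b\,\partial_z^2R-W'(x)\partial_zR-\frac{(\partial_z+\partial_w)R}{z-w}+\big(h(x,z)+O(1/N)\big)R,
\]
where the $O(1/N)$ term is holomorphic in $z$.
\end{prop}

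\begin{proof}
We have $\partial_j(R/(z-x_j))=R/((z-x_j)(w-x_j))$. Hence $\sum\partial_jv_j=R\,(S(w)-S(z))/(z-w)+O(R/N)$, which gives the third term. The interaction contributes
\[
bR\sum_{i\ne j}\Big(\frac1{(z-x_i)(z-x_j)}+\theta_z[x_i,x_j]\Big).
\]
The first sum is $P''(z)/P(z)$, and the missing diagonal of the second is $O(1/N)$. The potential contributes $-W'(x)S(z)R$, plus $R$ times the first sum in $h$.
\end{proof}

For $w=z$ we recover the usual equation: with $v_j=\tau(x_j)/(z-x_j)$,
\begin{equation}\label{first}
\D v=Q+(b-1)S'+O(1/N),\qquad Q=bS^2-W'(x)S+h(x,z).
\end{equation}
The energy is stationary at $\mu_V$ under transport along $\tau(t)/(z-t)$. This gives
\begin{equation}\label{eq}
bm^2-W'(x)m+\bar h(x,z)=0,\qquad\text{so that}\quad Q=U\,(bS+bm-W'(x))+h-\bar h .
\end{equation}

Let $\varpi=(\tau W')[x,\cdot]$, so that $\varpi^{(p)}=O(N^{-1-p})$ for $p\le2$. The summand in the first sum of $h$ is $\varpi(x_j)-(z-x)\varpi(x_j)/(z-x_j)$. Hence
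\begin{equation}\label{hbounds}
\begin{gathered}
|h(x,z)-h(x,x)|\lesssim\frac{|z-x|}N\Big(1+\sum_j\frac1{|z-x_j|}\Big),\\
|(h-\bar h)(x,x+i\eta)|\lesssim\frac\Lambda N\qquad(\eta=0\text{ or }\eta\ge1).
\end{gathered}
\end{equation}
The second bound comes from Proposition \ref{rigid}. It is applied with $d=N$ to $\varpi$ and to one variable of $\theta_z[\cdot,\cdot]$, and to the dyadic pieces of $\eta\varpi(t)/(z-t)$, which have size $\eta/(Nd)$ at distance $d\ge\eta$ from $x$.

The first bound has an analogue for $\bar h$. Let $z=x+i\eta$ and $\eta\downarrow0$ in \eqref{eq}. Since $\Im m\to-k(x)/2$, the real polynomial $b\zeta^2-W'(x)\zeta+\bar h(x,x)$ has the roots
\[
m_x=W'(x)/\beta-ik(x)/2
\]
and $\overline{m_x}$. Its coefficients have $x$-derivatives $O(1/N)$, and $\Im m<0$ in the upper half-plane. Therefore
\begin{equation}\label{mx}
|\partial_xm_x|\lesssim\frac1N,\qquad|m(x+i\eta)-m_x|\lesssim\frac\eta N\log\frac N\eta\qquad(0<\eta\le c_0N/2).
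\end{equation}

The next proof is the moment argument of \cite{BMP}, with \eqref{hbounds} in place of analyticity of $V$.

\begin{prop}\label{local}
For $x\in\I$ and $1\le\eta\le c_0N/2$, we have $|U(x+i\eta)|\le Z/\eta+C\Lambda/N$, where $Z$ depends on the point and is uniformly sub-Gaussian.
\end{prop}

\begin{proof}
The factor $bS+bm-W'(x)$ in \eqref{eq} equals $bU+O(1)$, and its imaginary part is at most $b\Im m\le-c$. Hence $|U|(1+|U|)\lesssim|Q|+\Lambda/N$, which gives
\[
|U|\lesssim|Q|\wedge|Q|^{1/2}+\Lambda/N,\qquad|S|\lesssim(1+|Q|)^{1/2}.
\]
We have $\sum|z-x_j|^{-2}=|\Im S|/\eta$ and $|\partial_jh|\lesssim(N|z-x_j|)^{-1}+N^{-2}$. It follows that $|S'|\lesssim(1+|Q|)^{1/2}/\eta$ and $|v\cdot\nabla Q|+|v\cdot\nabla\bar Q|\lesssim(1+|Q|)/\eta^2$. Test \eqref{first} against $\bar Q|Q|^{2q-2}$. By H\"older's inequality, $A=\|Q\|_{2q}$ satisfies
\[
A^2\le CA(1+A)^{1/2}/\eta+Cq(1+A)/\eta^2
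\]
with $C$ independent of $q$. So $A\le C(\sqrt q/\eta+q/\eta^2)$, and $\eta(|Q|\wedge|Q|^{1/2})$ is sub-Gaussian.
\end{proof}

Since $c_0$ may be decreased, we use \eqref{mx} and Proposition \ref{local} for all $x\in10\I$ and $\eta\le10c_0N$. Bounding counts by $\Im S$, we see that the number of particles in a unit interval of $10\I$ has bounded moments. Likewise $\|\sum_j|z-x_j|^{-1}\|_q\lesssim\log N$ if $\Re z\in10\I$ and $|\Im z|\ge1$.

For $0<\eta\le1$ we have $|S(x+i\eta)|\le2|S(x+i)|/\eta$, hence $|U(x+i\eta)|\le Z/\eta$. Apply the Helffer--Sj\"ostrand formula $M(\varphi)=-\frac1\pi\int_{\mathbb C}U\,\bar\partial\tilde\varphi$ with $\tilde\varphi=(\varphi+i\eta\varphi')\omega(\eta/\sigma)$. For $\varphi\in C_c^2(10\I)$ and $1\le\sigma\le c_0N$ it gives
\begin{equation}\label{HS}
|M(\varphi)|\lesssim\big(\sigma\|\varphi''\|_{L^1}+\sigma^{-1}\|\varphi\|_{L^1}\big)\big(Z+\sigma\Lambda/N\big).
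\end{equation}

\begin{prop}\label{gauss}
Let $L\to\infty$ and $L\log N/N\to0$, and put $\tilde U(\zeta)=LU(L\zeta)$. Let $\nu$ be a complex measure with compact support in the open upper half-plane. Then $\Re\int\tilde U\,d\nu$ converges, in law and in moments, to a centred Gaussian variable with variance
\[
-\frac1\beta\iint\frac{d\nu(\zeta)\,\overline{d\nu(\zeta')}}{(\zeta-\bar\zeta')^2}.
\]
\end{prop}

\begin{proof}
We use Stein's identity, as in \cite{LLW}. The estimates below hold in every $L^q(\PP)$, locally uniformly in $\zeta,\zeta'$. Take $z=L\zeta$ and $x=\Re z$ in \eqref{first}. By Proposition \ref{local}, \eqref{mx} and Cauchy's estimate, $\tilde U=O(1)$, $LS'=o(1)$ and $2bm-W'(x)=-ib+o(1)$. So $\tilde U(\zeta)=\frac ibL\,\D v+o(1)$, and for smooth uniformly bounded $F$,
\begin{equation}\label{stein}
\E[\tilde U(\zeta)F]=-\tfrac ib\,\E[L\,v\cdot\nabla F]+o(1).
\end{equation}
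Moreover
\[
L\,v\cdot\nabla\tilde U(\zeta')=-\partial_{\zeta'}\frac{S(L\zeta)-S(L\zeta')}{\zeta'-\zeta}+o(1).
\]
This tends to $0$ if $\Im\zeta'>0$, and to $-i(\zeta-\zeta')^{-2}$ if $\Im\zeta'<0$. Let $X=\Re\int\tilde U\,d\nu$, and let $\sigma^2$ be the announced variance. Taking $F=e^{\pm itX}$ gives $\E[Xe^{itX}]=it\sigma^2\E e^{itX}+o(1)$, locally uniformly in $t$. This identifies the limit, and all moments of $X$ are bounded.
\end{proof}

\subsection{A recursion below the critical frequency}

Define
\[
\phi(y)=e^{-m_xy}\,\frac{P(w+y)}{P(w)},\qquad a_n(x,w)=\phi^{(n)}(0).
\]
We treat $x$ and $w$ as independent variables when differentiating, and then evaluate at $w=x+i\eta$. Thus $a_1=S(w)-m_x$ and $\partial_xa_n=-n(\partial_xm_x)a_{n-1}$. With $z=w+y$, Proposition \ref{loop} becomes
\[
e^{-m_xy}\D v=b\phi''-ibk(x)\phi'-y^{-1}\partial_w\phi+\big(h(x,z)-\bar h(x,x)+O(1/N)\big)\phi .
\]
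Differentiate $n-1$ times at $y=0$ and divide by $b$. This gives the recursion
\begin{equation}\label{rec}
\Big(ik(x)+\frac{\partial_w}{bn}\Big)a_n=a_{n+1}+\varepsilon_n-\D v^{(n)},\qquad v_j^{(n)}=\frac{\tau(x_j)}b\,\partial_y^{n-1}\frac{\phi(y)}{w+y-x_j}\Big|_{y=0},
\end{equation}
where $\varepsilon_n$ comes from the last term. We estimate these derivatives on a circle that reaches into the lower half-plane.

\begin{lem}\label{circle}
Let $x\in\I$, $1\le n\le N^{1/3}$, $\eta\ge1$ and $|\eta-n/2|\le2$. For $|y|=n$ put $z=w+y$, $z^*=\Re z+i(1\vee|\Im z|)$ and $\phi^*(y)=|e^{-m_xy}P(z^*)/P(w)|$. Then
\[
\|\phi^*(y)\|_q\lesssim e^{k(x)n/2}\varrho(y),\qquad\varrho(y)=\exp\Big(\tfrac12\big((\Im z)_--\tfrac n2\big)+C\log^2\frac n{\Im z^*}\Big),
\]
and $\varrho$ has mean $O(n^{-1/2})$ on the circle. Consequently, with $e_n(x)=e^{(k(x)/2-1)n}$,
\[
\|a_p\|_q\lesssim e_n\quad(|p-n|\le1),\qquad\|\varepsilon_n\|_q\lesssim\frac{n\log N}N\,e_n .
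\]
\end{lem}

\begin{proof}
Since $\Im m_x=-k/2$, we have $\phi^*(y)\lesssim e^{k(\Im z)_-}\exp|\int_w^{z^*}(S-m_x)|$. Integrate horizontally and then vertically. By \eqref{mx} and Proposition \ref{local}, the integral is at most
\[
C+\big(1+|\log(n/\Im z^*)|\big)Z+Cn\Lambda/N .
\]
This gives the first bound, because $k\ge1/2$ and $(\Im z)_-\le n/2+2$. Where $\Im z\le-n/4$, we have $\varrho(y)\lesssim e^{-|y+in|^2/4n}$. Elsewhere $\varrho$ is exponentially small in $n$. This gives the mean.

Since $|z-x_j|\le|z^*-x_j|$ for all $j$, we have $|\phi|\le\phi^*$ and $|\phi|/|z-x_j|\le\phi^*/|z^*-x_j|$. The last two bounds follow from Cauchy's formula, $n!\,n^{-n}\asymp\sqrt n\,e^{-n}$, and \eqref{hbounds}.
\end{proof}

Let $g(w)=\int e^{-i\xi w}d\gamma(\xi)$, where $\gamma$ is a complex measure with compact support in $(0,\infty)$. Put
\[
g_n(x,w)=\int e^{-i\xi w}\prod_{p=1}^n\Big(ik(x)+\frac{i\xi}{bp}\Big)^{-1}d\gamma(\xi),
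\]
so that $g_0=g$ and $(ik-\partial_w/(bn))g_n=g_{n-1}$. For $\chi\in C^1_c(\I)$ and $\eta_n=1+n/2$, define
\[
I_n=\int\chi(x)\,(g_{n-1}a_n)(x,x+i\eta_n)\,dx .
\]

\begin{lem}\label{expand}
Suppose that $e_n\big(|g_{n-1}|+|g_n|+\frac Nn|\partial_xg_n|\big)\le p_n(x)$ for $x\in\supp\chi$ and $\eta\in[\eta_n,\eta_{n+1}]$. Then, for $n_0\le N^{1/3}$, there is a vector field $v$ such that $I_1=I_{n_0}+\D v+\Err$, with
\[
\|I_{n_0}\|_2\lesssim\int|\chi|p_{n_0},\qquad\|\Err\|_2\lesssim\sum_{n<n_0}\int\Big(|\chi'|+\frac{n\log N}N|\chi|\Big)p_n .
\]
Moreover, for all random variables $G_j$ such that $|G_j|\le G(x_j)$ with $G$ deterministic,
\[
\E\Big|\sum_jv_jG_j\Big|\lesssim[G]\sum_{n<n_0}\|\chi p_n\|_{L^2},\qquad\text{where }[G]^2=\sum_{p\in\mathbb Z}\sup_{[p,p+1]}G^2 .
\]
\end{lem}

\begin{proof}
If $F(x,w)$ is holomorphic in $w$ and compactly supported in $x$, then along a horizontal line
\begin{equation}\label{slow}
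\int\partial_wF\,dx=-\int\partial_xF\,dx,\qquad\frac d{d\eta}\int F\,dx=-i\int\partial_xF\,dx .
\end{equation}
Multiply \eqref{rec} by $\chi g_n$ and integrate at height $\eta_n$. Use \eqref{slow} to move $\partial_w$ onto $g_n$, and then to raise $\int\chi g_na_{n+1}$ to height $\eta_{n+1}$. We obtain $I_n=I_{n+1}-\D\int\chi g_nv^{(n)}dx$, up to integrals of $\chi g_n\varepsilon_n$, $\partial_x(\chi g_na_n)$ and $\partial_x(\chi g_na_{n+1})$. Summing over $n$ and using Lemma \ref{circle} gives the first two bounds, with $v=-\sum_{n<n_0}\int\chi g_nv^{(n)}dx$.

For the last bound, let $\mathcal C(z)=\sum_j\tau(x_j)G_j/(z-x_j)$. Then $b\sum_jv^{(n)}_jG_j=\partial_y^{n-1}(\phi(y)\mathcal C(w+y))|_{y=0}$. On the circle $|y|=n$ we have $|\phi\,\mathcal C|\le\phi^*\mathcal C^*$, where $\mathcal C^*(z)=|\mathcal C(z)|$ if $|\Im z|\ge1$, and otherwise
\[
\mathcal C^*(z)=|\mathcal C(z^*)|+2\sum_j\frac{\tau(x_j)|G_j|}{|z^*-x_j|^2}.
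\]
By Plancherel's theorem, the $L^2$ norm of $\mathcal C^*$ on any horizontal line is at most a constant times that of $t\mapsto\sum_j\tau(x_j)|G_j|/(1+(t-x_j)^2)$. Unit intervals of $\supp\tau$ contain a number of particles with bounded second moment, so $\E\int(\mathcal C^*)^2dx\lesssim[G]^2$. Now apply Cauchy's formula, Lemma \ref{circle}, and, for each fixed $y$, the Cauchy--Schwarz inequality in $\PP$ and in $x$.
\end{proof}

\subsection{Complex transport above the critical frequency}

Let $\widetilde W$ be obtained from $\tau W$ by the Fourier multiplier $\omega(N^{1/4}\xi)$. It is entire, $|\widetilde W-W|\lesssim N^{-2}$ on $2\I$, and $|\widetilde W''(z)|\lesssim1/N$ for $|\Im z|\le N^{1/4}$. Replacing $W$ by $\widetilde W$ on $2\I$ multiplies the density of the ensemble by a factor in $[1/2,2]$, so all the moment bounds above persist. Let $\rho_1,\rho_2$ be the correlation functions of this modified ensemble.

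\begin{lem}\label{analytic}
Fix $B\ge1$. There is $r_0$ such that the following holds for $x,x'\in\I$.
\begin{enumerate}
\item[(i)] $\rho_1(x)+\int_{|u|\le r_0}\rho_2(x,x+u)\,du\lesssim1$.
\item[(ii)] The function $\rho_2$ extends holomorphically to a neighbourhood of the set of points $(x+it,x'+it')$ with $r=|x-x'|\ge r_0$ and $|t|,|t'|\le B\log r$. On this set,
\[
|\rho_2(x+it,x'+it')|\lesssim\exp\Big(\frac{\beta\,\big(k(x)^2t^2+k(x')^2t'^2\big)}{8\log r}\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{The transport.} Let $D$ be a large constant and $\jp s=D+|s|$. Until $D$ is fixed, constants do not depend on it. Choose $r_0$ so that $Y=r/10$ satisfies $\log r\le2\log(Y/D)$ for $r\ge r_0$, and put
\[
\psi(s)=\int_D^Y\omega(s/a)\frac{da}a .
\]
This function is even and supported in $[-2Y,2Y]$. It equals $\log(Y/D)$ on $[-D,D]$, and $|\psi^{(p)}(s)|\lesssim\jp s^{-p}$ for $p\ge1$. Since $\hat\psi(\xi)=\xi^{-1}\int_{D\xi}^{Y\xi}\hat\omega$ and $\int_0^\infty\hat\omega=\pi$,
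\begin{equation}\label{cost}
\iint\psi[s,s']^2ds\,ds'=\int|\xi||\hat\psi|^2d\xi=2\pi^2\log(Y/D)+O(1).
\end{equation}
For $\zeta\in\mathbb C^2$ with $|\zeta_1|,|\zeta_2|\le2B\log r$, set
\[
\psi_\zeta=\frac{\zeta_1\psi(\cdot-x)+\zeta_2\psi(\cdot-x')}{\log(Y/D)},\qquad\Theta=\mathrm{id}+\psi_\zeta,
\]
\[
J_\zeta=\prod_j\Theta'(x_j)\,e^{\widetilde W(x_j)-\widetilde W(\Theta(x_j))}\prod_{i<j}\Theta[x_i,x_j]^\beta .
\]
For $D$ large, $|\psi_\zeta'|\le1/2$, so $J_\zeta$ is holomorphic in $\zeta$. Let $\mathsf p$ be the joint density. For real $\zeta$ and $|x_1-x|,|x_2-x'|\le1$, the change of variables $\Theta$ gives
\[
\rho_2(x_1+\zeta_1,x_2+\zeta_2)=N(N-1)\int\mathsf p\,J_\zeta\,dx_3\cdots dx_N .
\]
This provides the extension, and the extensions around different $(x,x')$ agree by uniqueness. Now take $\zeta=i\mathbf t$ with $\mathbf t=(t,t')$ real. The integral of $|\rho_2(x_1+it,x_2+it')|$ over the above square is at most $\E[nn'|J_{i\mathbf t}|]$, where $n,n'$ count the particles within distance $1$ of $x,x'$. By the mean value inequality on unit polydiscs, it suffices to prove the bound in (ii) for $\|J_{i\mathbf t}\|_2$. The terms linear in $\mathbf t$ only affect the phase, so
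\begin{equation}\label{modJ}
\log|J_{i\mathbf t}|\le\frac\beta4\sum_{i,j}\psi_{\mathbf t}[x_i,x_j]^2+\frac12\sum_j\psi_{\mathbf t}'(x_j)^2+\frac CN\sum_j\psi_{\mathbf t}(x_j)^2 .
\end{equation}

\textbf{Discrepancy.} Let $\nu_0$ have density $k(x)/2\pi$ on $x+\I$. Let $\Delta(s)$ be the primitive of $\sum\delta_{x_j}-\nu_0$ from $x$ to $x+s$. For $s\in\I$, bound the indicator function above and below by smooth functions with transitions of width $\sigma=(1+|s|)^{1/2}$. Then \eqref{HS} and $|k'|\lesssim1/N$ give
\[
|\Delta(s)|\lesssim(1+|s|)^{1/2}Z+(1+|s|)\Lambda/N+s^2/N .
\]
For other $s$, $|\Delta(s)|\lesssim N$. Hence
\[
T:=\int|\Delta(s)|\jp s^{-2}ds\lesssim1+D^{-1/2}Z+\Lambda\log N/N .
\]
Since $\Lambda^2\le N\Lambda$, for any given $C$ we have $\E e^{CT^2}\lesssim1$ once $D$ is large. Define $T'$ in the same way from $x'$.

\textbf{The sums in \eqref{modJ}.} Write $\Psi=\psi[s,s']$. For $\jp s\le\jp{s'}$ and $l=1+\log(\jp{s'}/\jp s)$,
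\[
|\Psi|\lesssim\frac l{\jp{s'}},\quad|\partial_s\Psi|\lesssim\frac1{\jp s\jp{s'}},\quad|\partial_{s'}\Psi|\lesssim\frac l{\jp{s'}^2},\quad|\partial_s\partial_{s'}\Psi|\lesssim\frac1{\jp s\jp{s'}^2}.
\]
Indeed, if $|s-s'|\le\jp{s'}/2$ these follow from the bounds on $\psi^{(p)}$, and otherwise from $|\psi(s)-\psi(s')|\lesssim l$. They imply $\int|\partial_s\Psi^2|\,ds'\lesssim\jp s^{-2}$ and $|\partial_s\partial_{s'}\Psi^2|\lesssim\jp s^{-2}\jp{s'}^{-2}$. Integrating by parts against $\Delta$ and using \eqref{cost}, we get
\[
\sum_{i,j}\psi[x_i-x,x_j-x]^2\le\frac{k(x)^2}2\log(Y/D)+C(1+T^2).
\]
In the same way $\sum\psi'(x_j-x)^2\lesssim1+T$, and $\sum(\psi+\psi^2)(x_j-x)\lesssim Y(1+T)$.

The supports of the two bumps are at distance at least $r/2$. The cross term in the first sum of \eqref{modJ} is therefore at most
\[
Cr^{-2}\sum_i\psi(x_i-x)\sum_j\psi(x_j-x')\lesssim(1+T)(1+T').
\]
Altogether,
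\[
\log|J_{i\mathbf t}|\le\frac{\beta\,\big(k(x)^2t^2+k(x')^2t'^2\big)}{8\log(Y/D)}+C(1+T^2+T'^2).
\]
Fix $D$ large. Replacing $\log(Y/D)$ by $\log r$ changes the first term by $O(1)$, and (ii) follows.

For (i), use a single bump with $D'=D\vee2r_0$ in place of $D$, with $Y=eD'$ and $|\zeta|\le2$. It translates $x$ and $x+u$ together. So the left side of (i) extends holomorphically in $x$, and the same estimates bound it.
\end{proof}

\subsection{Control of the linear statistics}

Define $f_K$ by $\hat f_K(\xi)=\omega(\xi/K)\hat f(\xi)$.

\begin{prop}\label{var}
Let $f\in H^{1/2}$ be real and supported in $[-1,1]$. Suppose that $1/\log L\le\delta\le1/20$, $L\le c\delta N$ and $1\le K\le L/100$. Put
\[
\kappa=\delta^{-1}+\int_1^Lu^{-4(1-5\delta)/\beta}du,\qquad\epsilon=\frac{L\log N}{N\sqrt K}.
\]
Then
\[
\|X_N(f-f_K)\|_2^2\lesssim\int_{|\xi|\ge K}|\xi||\hat f|^2+L\kappa\int_{|\xi|\ge L/16}|\hat f|^2+\big(\epsilon+\epsilon^2+L^{-1/3}\big)^2\|f\|_{H^{1/2}}^2 .
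\]
\end{prop}

\begin{proof}
By density and Fatou's lemma we may assume that $f$ is smooth. Let $F=f(\cdot/L)$. Using a smooth even partition of unity in frequency, write
\[
(f-f_K)(\cdot/L)=\sum_\sigma F^{\rm lo}_\sigma+\sum_\sigma F^{\rm mid}_\sigma+F^{\rm hi},
\]
where $\sigma$ runs over dyadic scales and the pieces are as follows.
\begin{itemize}
\item $F^{\rm lo}_\sigma$, for $1\lesssim\sigma\lesssim L/K$, has spectrum where $|\xi|\asymp1/\sigma$ and $K/L\le|\xi|\le1/4$.
\item $F^{\rm mid}_\sigma$, for $1\le\sigma\lesssim1/\delta$, has spectrum where $1-|\xi|\asymp1/\sigma$ and $|\xi|\ge1/16$.
\item $F^{\rm hi}$ has spectrum in $|\xi|\ge1-2\delta$.
\end{itemize}
The $p$-th derivative of each multiplier is $O(\sigma^p)$, with $\sigma=1/\delta$ for $F^{\rm hi}$.

\medskip\noindent\textbf{Step 1: one piece below the critical frequency.}
Write $F^{\rm lo}_\sigma$ or $F^{\rm mid}_\sigma$ as $2\Re g$, with $g(w)=\int_0^\infty e^{-i\xi w}d\gamma(\xi)$. Choose $\xi_0<1$ exceeding $\max\supp\gamma$ by an amount of order $1/\sigma$, and put $\delta_0=1-\xi_0$. We can arrange that $\xi_0\asymp1/\sigma$ and $\delta_0\asymp1$ for low pieces, and that $\delta_0\asymp1/\sigma$ for middle pieces. Let
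\[
g^*(x)=\sup_{\eta\in\R}e^{-\xi_0\eta_+}|g(x+i\eta)| .
\]
For $\eta<0$ the function $g(x+i\eta)$ is a Poisson integral, and for $\eta>0$ so is $e^{i\xi_0w}g(w)$. Hence $\|g^*\|_{L^2}\lesssim\|g\|_{L^2}$ by the maximal theorem. The multiplier that produces $e^{-\xi_0\eta_+}g(\cdot+i\eta)$ from $F$ has derivatives $O(\sigma^p)$, uniformly in $\eta$. Thus
\begin{equation}\label{tail}
g^*(x)\lesssim\|f\|_{L^2}L\sigma^9|x|^{-10}\quad(|x|\ge2L),\qquad\|g^*\|_{L^1}\lesssim\sqrt{L\sigma}\,\|f\|_{H^{1/2}} .
\end{equation}

Take $\chi=\omega(\cdot/Y)$ with $Y=c_1\delta_0N$, where $c_1$ is so small that $\supp\chi\subset\I$ and $|k-1|\le\delta_0/4$ on $\supp\chi$. Our assumption on $L$ gives $Y\ge2L$.

The function $\xi\mapsto\prod_{p\le n}k/(k+\xi/(bp))$ is the Laplace transform of a sum of exponential variables. So $(ik)^ng_n(x,w)$ is an average of the values $g(w-is)$, $s\ge0$. Similarly $\partial_kg_n$ is $k^{-n-1}$ times a sum of $n$ such averages, up to a phase. Therefore
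\[
|g_n|+\frac Nn|\partial_xg_n|\lesssim k^{-n}e^{\xi_0\eta}g^*(x).
\]
Since $\frac k2-1-\log k+\frac{\xi_0}2\le|k-1|-\frac{\delta_0}2\le-\frac{\delta_0}4$, Lemma \ref{expand} applies with $p_n=Ce^{-\delta_0n/4}g^*$. We take $n_0=\lceil4\delta_0^{-1}\log N\rceil$, so that $\|I_{n_0}\|_2\lesssim\|g^*\|_{L^1}/N$.

It remains to relate $I_1$ to $M(g)$. By Cauchy's formula, $M(g)=\frac i{2\pi}\int gU\,dx$ on the line $\Im w=1/\xi_0$. Insert $\chi$, move the line to height $\eta_1$ by \eqref{slow}, and replace $U$ by $a_1$. By \eqref{crude} and \eqref{mx},
\[
\Big|M(g)-\frac i{2\pi}I_1\Big|\lesssim\Lambda\Big(\xi_0+\frac{\log N}Y\Big)\int_{|x|\ge Y}g^*+\frac{\log N}N\|g^*\|_{L^1}.
\]
Taking real parts, we have written $M(2\Re g)=\D v+\Err$ with new $v$ and $\Err$. If $G$ has spectrum in $[-1,1]$, then $[\,|G'|\,]\lesssim\|G'\|_{L^2}$ by the Sobolev and Bernstein inequalities. Hence
\begin{equation}\label{bilinear}
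|\E[M(2\Re g)M(G)]|\lesssim\delta_0^{-1}\|g\|_{L^2}\|G'\|_{L^2}+\|\Err\|_2\|M(G)\|_2 .
\end{equation}
By \eqref{tail}, a low piece has
\[
\|\Err\|_2\lesssim\Big(\frac{\sqrt{L\sigma}\log N}N+\frac{L\sigma^8\log^2N}{N^9}\Big)\|f\|_{H^{1/2}},
\]
and a middle piece has $\|\Err\|_2\lesssim N^{-1/2}(\log N)^C\|f\|_{H^{1/2}}$. Summing over all pieces,
\begin{equation}\label{errors}
\sum\|\Err\|_2\lesssim(\epsilon+\epsilon^2+N^{-1/3})\|f\|_{H^{1/2}} .
\end{equation}

\medskip\noindent\textbf{Step 2: summing these pieces.}
Let $G_\sigma=\sum_{\sigma'\ge\sigma}F^{\rm lo}_{\sigma'}$ and $A=\max_\sigma\|M(G_\sigma)\|_2$. Let $\alpha_\sigma^2$ be the integral of $|\xi||\hat F|^2$ over the spectrum of $F^{\rm lo}_\sigma$. Then $\|F_\sigma^{\rm lo}\|_{L^2}\lesssim\sigma^{1/2}\alpha_\sigma$ and $\|G_\sigma'\|_{L^2}\lesssim\sum_{\sigma'\ge\sigma}\sigma'^{-1/2}\alpha_{\sigma'}$. We have
\[
\E M(G_\sigma)^2-\E M(G_{2\sigma})^2=\E[M(F_\sigma^{\rm lo})M(G_\sigma+G_{2\sigma})].
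\]
Applying \eqref{bilinear} and summing gives
\[
A^2\lesssim\sum_{\sigma\le\sigma'}(\sigma/\sigma')^{1/2}\alpha_\sigma\alpha_{\sigma'}+A\sum\|\Err\|_2\lesssim\int_{|\xi|\ge K}|\xi||\hat f|^2+A\sum\|\Err\|_2 .
\]
For a middle piece, \eqref{bilinear} with $G=F^{\rm mid}_\sigma$ gives $\|M(F_\sigma^{\rm mid})\|_2\lesssim\sigma^{1/2}\|F_\sigma^{\rm mid}\|_{L^2}+\|\Err\|_2$. The sum of the first terms over $\sigma$ is at most $C(\delta^{-1}L\int_{|\xi|\ge L/16}|\hat f|^2)^{1/2}$. Together with \eqref{errors}, this settles the low and middle pieces.

\medskip\noindent\textbf{Step 3: the high piece.}
Split $F^{\rm hi}=g_++g_-$ according to the sign of the frequency. For $t\ge0$,
\[
\|g_\pm(\cdot\pm it)\|_{L^2}\le e^{-(1-2\delta)t}\|F^{\rm hi}\|_{L^2}.
\]
Since $\delta\ge1/\log L$, we also have $|g_\pm(x\pm it)|\le C_p\|f\|_{L^2}|x|^{-p}$ for $|x|\ge2L$ and every $p$. As $\sum(1+x_j^2)^{-1}=|\Im S(i)|$ has bounded moments, the region $|x|>5L$ contributes $O(L^{-1}\|f\|_{L^2})$ to $\|M(F^{\rm hi})\|_2$. An integration by parts, with $|k'|\lesssim1/N$, gives
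\[
\Big|\int_{|x|\le5L}F^{\rm hi}d\mu\Big|\lesssim\|F^{\rm hi}\|_{L^2}+L^{-1}\|f\|_{L^2}.
\]

We are left with the second moment of $\sum_{|x_j|\le5L}F^{\rm hi}(x_j)$, which we may compute in the modified ensemble. By Lemma \ref{analytic}(i), the diagonal term is $O(\|F^{\rm hi}\|_{L^2}^2)$. The off-diagonal term is the sum over signs $s,s'$ of
\[
\iint_{[-5L,5L]^2}g_s(x)g_{s'}(x')\rho_2(x,x')\,dx\,dx' .
\]
By Lemma \ref{analytic}(ii), with $B=1\vee(4/\beta)$, and Stokes' theorem, we may deform the square into the surface $(x+ist,x'+is't)$, where $u=x-x'$ and
\[
t=\tfrac4\beta\log|u|\;\big(1-\omega(u/r_0)\big)\,\omega(x/2L)\,\omega(x'/2L).
\]
The Jacobian is bounded. We consider three regions.
\begin{itemize}
\item If $|x|$ or $|x'|$ exceeds $2L$, one factor $g_\pm$ is smaller than any power of $L$. The other is bounded by a maximal function, and Lemma \ref{analytic} bounds the mass of $|\rho_2|$ by $L^C$. This region contributes $O(L^{-1}\|f\|_{L^2}^2)$.
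\item The rest of the region $|u|\le2r_0$ contributes $O(\|F^{\rm hi}\|_{L^2}^2)$, by Lemma \ref{analytic}.
\item In the remaining region $t=\frac4\beta\log|u|$, and $k^2\le1+\delta$ because $L\le c\delta N$. Hence $|\rho_2|\lesssim|u|^{4(1+\delta)/\beta}$.
\end{itemize}
In the last region, the Cauchy--Schwarz inequality in $x$ at fixed $u$ gives the bound
\[
C\|F^{\rm hi}\|_{L^2}^2\int_1^{4L}u^{-8(1-2\delta)/\beta+4(1+\delta)/\beta}du\lesssim\kappa\|F^{\rm hi}\|_{L^2}^2 .
\]
Since $\|F^{\rm hi}\|_{L^2}^2\lesssim L\int_{|\xi|\ge L/16}|\hat f|^2$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
If $\beta<4$, fix $\delta$ with $4(1-5\delta)>\beta$. If $\beta\ge4$, take $\delta=1/\log L$. In all cases $L\kappa\lesssim\Omega_\beta(L)$, and $L\le c\delta N$ because $\ell\log N\to0$. Proposition \ref{var} gives
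\begin{equation}\label{approx}
\lim_{K\to\infty}\limsup_{N\to\infty}\|X_N(f-f_K)\|_2=0 .
\end{equation}

Fix $K$ and define $\Phi$ by $\hat\Phi=e^{|\xi|}\hat f_K$, so that $f_K$ is the Poisson integral of $\Phi$ at height $1$. The function $\hat\Phi$ is continuous, compactly supported and smooth on each side of $0$. Hence $\Phi^{(p)}(x)=O(|x|^{-2-p})$. Split $\Phi$ with the cutoff $\omega(Lx/c_0N)$, and apply Proposition \ref{rigid} with $d=N$ to the Poisson integral of the outer part. This gives
\begin{equation}\label{poisson}
X_N(f_K)=-\frac1\pi\int\omega(Lx/c_0N)\,\Phi(x)\Im\tilde U(x+i)\,dx+O(\Lambda\ell^2).
\end{equation}
On the range of integration $\|\tilde U(x+i)\|_q\lesssim1$, by Proposition \ref{local}. As $\Phi\in L^1$, Proposition \ref{gauss} shows that $X_N(f_K)$ converges in law and in moments to a centred Gaussian variable with variance
\[
-\frac1{\beta\pi^2}\iint\frac{\Phi(x)\Phi(x')}{(x-x'+2i)^2}\,dx\,dx'=\frac1{\beta\pi^2}\int_0^\infty\xi e^{-2\xi}|\hat\Phi|^2d\xi=\sigma^2_{f_K}.
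\]
Letting $K\to\infty$ and using \eqref{approx} proves the first assertion. If $f\in C^2$, then \eqref{HS} with $\sigma=L$ bounds all moments of $X_N(f)$, so they converge.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main} and a subsequence argument, we may assume $\ell\ge(\log N)^{-2}$. In the macroscopic case, a partition of unity writes $f$ as a finite sum of functions to which Proposition \ref{var} applies with small constant $\ell$.

Fix $\delta$ so small that $L\kappa\lesssim L^{2s}$, and take $K=(\log N)^3$. Proposition \ref{var} allows us to replace $f$ by $f_K$, and Proposition \ref{rigid} then allows us to replace $f_K$ by $f_K\,\omega(\cdot/2)$. In the variable $\lambda$, we are left with a function $\varphi$ supported in a fixed compact subset of $(a_-,a_+)$, with $\|\varphi\|_{C^7}\le(\log N)^C$.

By \cite[Lemma 3.2]{BFG}, the equation $\beta\int\psi[\cdot,t]\,d\mu_V(t)-V'\psi=\varphi+\mathrm{const}$ has a solution with $\|\psi\|_{C^5}\lesssim\|\varphi\|_{C^7}$ on any compact interval. We cut it off outside the interval $J$ of Proposition \ref{rigid}, at an exponentially small cost. In the variables $\lambda_j$, the field $v_j=\psi(\lambda_j)/N$ satisfies
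\[
\D v=M(\varphi)+\frac{1-b}N\sum_j\psi'(\lambda_j)+\frac bN\iint\psi[t,t']\,dM(t)\,dM(t').
\]
By Proposition \ref{rigid} in each variable, the last term is $O(\Lambda^2\|\psi\|_{C^5}/N)$. So in $L^2(\PP)$,
\[
M(\varphi)=\D v+\mathfrak e(\varphi)+o(1),\qquad v\cdot\nabla M(\varphi)=-\mathfrak v(\varphi)+o(1),
\]
where $\mathfrak e(\varphi)=(b-1)\int\psi'd\mu_V$ and $\mathfrak v(\varphi)=-\int\psi\varphi'd\mu_V$ are Johansson's mean and variance. As in Proposition \ref{gauss}, $M(\varphi)$ is asymptotically $\mathcal N(\mathfrak e(\varphi),\mathfrak v(\varphi))$.

Put $\varsigma(t)=\sqrt{(t-a_-)(a_+-t)}$. On the support, $\psi(t)=-(\beta\pi^2S_V(t))^{-1}\int\varphi[t,t']\varsigma(t')^{-1}dt'$. Integrating by parts as in \cite{BL}, we find
\[
\mathfrak v(\varphi)=\frac1{2\beta\pi^2}\iint_{[a_-,a_+]^2}\varphi[t,t']^2\,\frac{\frac12(a_-+a_+)(t+t')-a_-a_+-tt'}{\varsigma(t)\varsigma(t')}\,dt\,dt' .
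\]
Also, $\mathfrak e(\varphi)$ is a constant times the integral of $\varphi/\varsigma$ against the Hilbert transform of $\rho_V'/S_V$, which is locally bounded in $(a_-,a_+)$. Both functionals are thus continuous in $H^{1/2}$ on functions supported in a compact subset of $(a_-,a_+)$. This proves the macroscopic statement. The last kernel equals $1$ on the diagonal, so $\mathfrak v(\varphi)\to\sigma_f^2$ and $\mathfrak e(\varphi)\to0$ when $\ell\to0$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

For fixed $N$, the map $f\mapsto X_N(f)$ is continuous from $H^s$ to random variables with the topology of convergence in probability. Suppose that $X_N(f)$ is tight for every $f\in H^s$ supported in $[-1,1]$. Then the Banach--Steinhaus theorem shows that $X_N(f_N)\to0$ in probability whenever such functions $f_N$ tend to $0$ in $H^s$. We contradict this in (a) and (b).

\subsection{The case $\beta>4$}

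Here $L\lesssim N^{1/4}$. Let $\chi=\omega(2\,\cdot/L)$ and $X=M(\chi e^{-ix})$. Thus $X=X_N(f_N)$ with $f_N(t)=\omega(2t)e^{-iLt}$, and $\|f_N\|_{H^s}\lesssim L^s$. We will show that
\begin{equation}\label{lower}
\E|X|\gtrsim L^{1-2/\beta}.
\end{equation}
Apply Proposition \ref{var}, with $K=1$ and $\delta=1/\log L$, to the real and imaginary parts of $f_N$. The low-frequency part $(f_N)_1$ is negligible by Proposition \ref{rigid}, so $\|X\|_2\lesssim L^{1-2/\beta}$. Then \eqref{lower} and the Paley--Zygmund inequality give $\PP(|X|\ge cL^{1-2/\beta})\ge c$, and (a) follows.

To prove \eqref{lower}, we run the recursion at the critical frequency. Take $g(w)=e^{-iw}$ and $n=\lfloor\varepsilon L\rfloor$, with $\varepsilon$ small and fixed. Since $k=1+O(L/N)$ on $\supp\chi$, Lemma \ref{expand} applies with $p_j=Cj^{-1/b}$ for $j\le n$. Green's formula for $(\chi+i\eta\chi')e^{-iw}$ in the half-plane $\eta<\eta_1$ gives $X=\frac i{2\pi}I_1+O(1)$ in $L^2(\PP)$. As $b>1$, we obtain
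\begin{equation}\label{X}
-2\pi iX=I_n+\D v+\Err,\qquad\|\Err\|_2\lesssim n^{1-1/b}.
\end{equation}

We compute $I_n$. Let $A(\zeta)=\exp M(\log(\zeta-\cdot))$ for $\zeta\notin\R$, and $\vartheta=2\pi\mu([0,\infty))$. The function $\int\log(\zeta-t)\,d\mu(t)$ jumps by $-2\pi i\mu([x,\infty))=-i\vartheta+ix+o(1)$ when $\zeta$ crosses the axis downwards at $x$. With \eqref{mx}, this gives, for $w=x+i\eta_n$, $|y|=n$ and $z=w+y$ in the lower half-plane,
\[
e^{-iw}\phi(y)=e^{-i\vartheta}e^{iy}\,\frac{A(z)}{A(w)}\,(1+o(1)).
\]
In Cauchy's formula for $e^{-iw}a_n$, the arc $|y+in|>n^{2/3}$ is negligible by Lemma \ref{circle}. On the rest of the circle $|z-\bar w|\lesssim n^{2/3}$, so $A(z)/A(\bar w)\to1$ in every $L^q(\PP)$ by Proposition \ref{local}. Hence
\[
e^{-iw}a_n=i^ne^{-i\vartheta}A(\bar w)/A(w)+o(1)\quad\text{in }L^2(\PP).
\]
Also $g_{n-1}=e^{-iw}\,i^{1-n}\,\Gamma(1+1/b)\,n^{-1/b}(1+o(1))$. Therefore
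\[
I_n=ie^{-i\vartheta}\,\Gamma(1+1/b)\,n^{-1/b}\Big(\int\chi(x)\frac{A(\bar w)}{A(w)}\,dx+o(L)\Big).
\]

Test \eqref{X} against $\mathcal O=A(iL)/A(-iL)$, which has modulus one. By Proposition \ref{gauss},
\[
\E\Big[\mathcal O\,\frac{A(\bar w)}{A(w)}\Big]=\E\exp\Big(2i\Im\int_w^{iL}U\Big)=\Big(\frac{2\varepsilon}{(x/L)^2+(1+\varepsilon/2)^2}\Big)^{1/b}+o(1).
\]
So $|\E[\mathcal OI_n]|\ge cL^{1-1/b}$ for large $N$, with $c$ independent of $\varepsilon$.

Finally, $|\partial_j\mathcal O|=G(x_j)$ with $G(t)=2L/(L^2+t^2)$, and $[G]\lesssim L^{-1/2}$. Lemma \ref{expand} gives $|\E[\mathcal O\,\D v]|\lesssim n^{1-1/b}$. Thus
\[
2\pi|\E[\mathcal OX]|\ge(c-C\varepsilon^{1-1/b})L^{1-1/b},
\]
and \eqref{lower} follows for $\varepsilon$ small. \qed

\begin{rem}\label{macro}
The constant $\Gamma(1+2/\beta)$ agrees with the pair correlation found in \cite{A}.

The lower bound also holds for $X-\E X$, because $\E\mathcal O\to0$. Indeed, \eqref{stein} gives $\E[\tilde U(\zeta)\mathcal O]=\E\mathcal O/(b(\zeta+i))+o(1)$. Integrating from $i$ to $iR$ and using Proposition \ref{gauss}, we get $\limsup|\E\mathcal O|\lesssim(\log R)^{-1/2}$ for every large $R$.

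As a function of $\lambda$, $\chi e^{-ix}$ has squared $H^s$ norm $O(N^{2s-1}L)$. Taking $L\asymp N^{1/4}$, we find that macroscopic statistics, with either centring, are not tight for some $f\in H^s$ supported in the bulk, whenever $2s-1<(1-4/\beta)/4$. So Johansson's conjecture fails for $\beta>4$. The version of \cite{Z} that we have seen states an $H^{1/2+\varepsilon}$ variance bound for all $\beta>0$. For $\beta>4$ and small $\varepsilon$, that statement is incompatible with the above.
\end{rem}

\subsection{The case $\beta=4$}

Here the $x_j$ converge in law, for the vague topology, to the $\mathrm{Sine}_4$ process of intensity $1/2\pi$. This process is stationary and mixing (see \cite{DM}). By \cite{M}, its centred linear statistics satisfy
\[
\E M(g)^2=\frac1{4\pi^2}\int|\hat g|^2\mathcal S,\qquad\mathcal S(\xi)=\frac{|\xi|}2-\frac{|\xi|}4\log\big|1-|\xi|\big|\quad(|\xi|\le2),
\]
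with $\mathcal S=1$ elsewhere.

For large $l\in2\pi\mathbb N$, put $g_p(x)=\omega(4(x/l-p))\cos x$. Under $\mathrm{Sine}_4$ we have $\E M(g_p)^2\gtrsim l\log l$. By the ergodic theorem there is $n$ such that $\sum_{p=1}^nM(g_p)^2\ge cnl\log l$ with probability at least $1/2$. Apply the Paley--Zygmund inequality to random signs, and then fix the signs. This gives a function $g=\sum_{p=1}^n\pm g_p$ with
\[
\PP\big(|M(g)|\ge c\sqrt{L_l\log l}\big)\ge c,\qquad L_l=(n+1)l,
\]
where $c$ does not depend on $l$. The same bound, with $c/2$, holds for the finite ensemble when $N\ge N_l$.

The function $g(L_l\,\cdot)$ is supported in $[0,1]$ and has $H^{1/2}$ norm $O(\sqrt{L_l})$. Let $N_l$ grow fast enough, and take $L=L_l$ between $N_l$ and the next threshold. These scales satisfy the assumptions of Theorem \ref{main}. The functions $g(L_l\,\cdot)/\sqrt{L_l\log l}$ tend to $0$ in $H^{1/2}$, while their statistics do not tend to $0$ in probability. This proves (b). \qed

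\subsection{The scale $1/\log N$}

We build a potential with a flat well outside the support, which traps about $\log N$ particles. Let $V_0(t)=bt^2/2$, whose equilibrium measure is the semicircle law on $[-2,2]$. The function $\zeta_0=V_0-\beta H-b$ vanishes on $[-2,2]$, and $\zeta_0'(t)=b\sqrt{t^2-4}$ for $t>2$. Put $V=V_0-p$, where $p(t)=0$ for $t\le5/2$ and
\[
p(t)=\zeta_0(t)\min(1,2t-5)-\tfrac b4(t-4)_+^2\qquad(t\ge5/2).
\]
Then $p\le\zeta_0$, with equality on $[3,4]$, so $\mu_V$ is still the semicircle law and Hypothesis \ref{hyp} holds at $0$. Moreover $p'(t)\asymp t$ on $(5/2,\infty)$.

Let $\mathcal Z_n$ be the part of the partition function with exactly $n$ particles above $5/2$. Let $\mathcal Z^0_j$ and $\E^0_j$ refer to $j$ particles with weight $e^{-NV_0}$. Then
\[
\mathcal Z_n=\binom Nn\mathcal Z^0_{N-n}\int_{(5/2,\infty)^n}\prod_{i<i'}|y_i-y_{i'}|^\beta e^{-N\sum V(y_i)}\,\E^0_{N-n}\Big[\mathbf 1_{\max\lambda_j\le5/2}\prod_{i,j}|y_i-\lambda_j|^\beta\Big]dy .
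\]
Let $1\le n\le\log N$. Mehta's integral \cite{M} and Stirling's formula give $\mathcal Z^0_{N-n}/\mathcal Z^0_N=N^{-bn}e^{bNn+O(n^2)}$.

We claim that the expectation is at most $\exp(\beta N\sum H(y_i)+Cn^2)$, and at least $\exp(\beta N\sum H(y_i)-Cn^2)$ when $y\in[3,4]^n$. To see this, majorise $\log|y-t|$ by $\varphi_y(t)=\frac12\log((y-t)^2+r(t))$. Here $r\ge0$ is smooth, vanishes on $[-9/4,9/4]$, and equals $1$ for $|t|\ge12/5$. The derivatives of $\varphi_y$ are bounded uniformly in $y>5/2$. By \cite{J}, $\sum_j\varphi_y(\lambda_j)$ has mean $(N-n)H(y)+O(n)$. By concentration for uniformly log-concave measures \cite[Section 4.4]{AGZ}, it is sub-Gaussian around this mean. This gives the upper bound, since $H(y)>0$. The lower bound follows from Jensen's inequality on the event $\max|\lambda_j|\le9/4$, whose probability tends to one.

Since $V-\beta H-b$ is nonnegative, vanishes on $[3,4]$ and grows quadratically, we obtain
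\[
\mathcal Z_n/\mathcal Z^0_N=N^{(1-b)n}e^{O(n^2)},\qquad\mathcal Z_0\le\mathcal Z_N^0 .
\]
As $b<1$, some $\mathcal Z_n/\mathcal Z^0_N$ exceeds $e^{c\log^2N}$. So, with probability tending to one, at least $c'\log N$ particles lie above $5/2$.

Now use $\E\,\D v=0$ for $v_j=1/(z-x_j)$, without cutoff. The derivative $V_0'$ is linear, and $x=2N\lambda$. With $W_0(x)=NV_0(\lambda)$, the identity reads
\[
\E\big[U\,(bU+2bm-W_0'(z))+(b-1)S'\big]+\E\sum_j\frac{p'(\lambda_j)}{2(z-x_j)}=0 .
\]
Take $z=L\zeta$ and multiply by $L=2N\ell$. Proposition \ref{local} still gives $\|\tilde U\|_q\lesssim1$, and we find
\[
\E\Im\tilde U(\zeta)=\mathfrak a_N+o(1),\qquad\mathfrak a_N=\frac\ell\beta\,\E\sum_j\frac{p'(\lambda_j)}{\lambda_j}\asymp1 .
\]
Both \eqref{approx} and \eqref{poisson} remain valid at this scale, because $\delta$ is fixed and $\epsilon\lesssim K^{-1/2}$. Hence $\|X_N(f)\|_2$ is bounded and
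\[
\E X_N(f)=-\frac{\mathfrak a_N}\pi\int f+o(1).
\]
Convergence in law to a centred variable would force $\E X_N(f)\to0$. This proves (c). \qed

\begin{thebibliography}{99}\small
\bibitem{AGZ} G. Anderson, A. Guionnet, O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.
\bibitem{A} T. Assiotis, BKT transition for $\mathsf{Sine}_\beta$, arXiv:2610.13484.
\bibitem{BFG} F. Bekerman, A. Figalli, A. Guionnet, Transport maps for $\beta$-matrix models and universality, \emph{Comm. Math. Phys.} 338 (2015).
\bibitem{BLS} F. Bekerman, T. Lebl\'e, S. Serfaty, CLT for fluctuations of $\beta$-ensembles with general potential, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{BL} F. Bekerman, A. Lodhia, Mesoscopic central limit theorem for general $\beta$-ensembles, arXiv:1605.05206 (version of May 2016).
\bibitem{BG} G. Borot, A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime, \emph{Comm. Math. Phys.} 317 (2013).
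\bibitem{BEY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau, Edge universality of beta ensembles, \emph{Comm. Math. Phys.} 332 (2014).
\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
\bibitem{BMP} P. Bourgade, K. Mody, M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, arXiv:2103.06841.
\bibitem{CH} A. Cohen, F. Hern\'andez, A simple bound on fluctuations in the 3D Coulomb gas, arXiv:2510.27129.
\bibitem{DL} P. Desrosiers, D.-Z. Liu, Selberg integrals, super-hypergeometric functions and applications to $\beta$-ensembles of random matrices, \emph{Random Matrices Theory Appl.} 4 (2015).
\bibitem{DM} L. Dumaz, M. Malvy, Long-range correlation of the $\mathrm{Sine}_\beta$ point process, arXiv:2603.15289.
\bibitem{G} S. M. Gorbunov, Gessel-type expansion for the circular $\beta$-ensemble and central limit theorem for the sine-$\beta$ process for $\beta\le2$, arXiv:2510.15172.
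\bibitem{JM} T. Jiang, S. Matsumoto, Moments of traces of circular beta-ensembles, \emph{Ann. Probab.} 43 (2015).
\bibitem{J} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, \emph{Duke Math. J.} 91 (1998).
\bibitem{L} G. Lambert, Mesoscopic central limit theorem for the circular $\beta$-ensembles and applications, arXiv:1902.06611.
\bibitem{LLW} G. Lambert, M. Ledoux, C. Webb, Quantitative normal approximation of linear statistics of $\beta$-ensembles, \emph{Ann. Probab.} 47 (2019).
\bibitem{LS} B. Landon, P. Sosoe, Almost-optimal bulk regularity conditions in the CLT for Wigner matrices, arXiv:2204.03419.
\bibitem{MS} O. McBryan, T. Spencer, On the decay of correlations in $SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} 53 (1977).
\bibitem{M} M. L. Mehta, \emph{Random Matrices}, 3rd ed., Elsevier, 2004.
\bibitem{P} L. Peilen, Local laws and a mesoscopic CLT for $\beta$-ensembles, arXiv:2208.14940.
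\bibitem{QV} Y. Qu, B. Valk\'o, On the pair correlation function of the $\mathrm{Sine}_\beta$ process, arXiv:2509.15446.
\bibitem{ST} E. Saff, V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.
\bibitem{Sh} M. Shcherbina, Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime, \emph{J. Stat. Phys.} 151 (2013).
\bibitem{SW} P. Sosoe, P. Wong, Regularity conditions in the CLT for linear eigenvalue statistics of Wigner matrices, \emph{Adv. Math.} 249 (2013).
\bibitem{T} E. Thoma, A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits, arXiv:2501.02733.
\bibitem{VV} B. Valk\'o, B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel, \emph{Invent. Math.} 177 (2009).
\bibitem{Z} A. Zhang, Almost-optimal bulk regularity conditions in the CLT for G$\beta$E, arXiv:2610.24211 (also listed as \emph{Almost-optimal CLT for G$\beta$E via Lorentzian polynomials}).
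\end{thebibliography}

\end{document}
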